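\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\renewcommand{\S}{\mathbb S}
\newcommand{\Reg}{\mathcal R}
\newcommand{\GL}{\mathrm{GL}^+}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\begin{document}
\title{Non-removability of sets of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact set $X\subset\S^n$, $n\geq2$, with empty interior is mapped onto a set of measure zero by a homeomorphism of $\S^n$ that is $(1+\varepsilon)$-quasiconformal off $X$. Hence all compact sets of positive measure are non-removable for quasiconformal maps, which answers questions of Bishop and of Ntalampekos and Wu. The latter authors mapped every Sierpi\'nski space onto a set of positive measure; we conclude that every value smaller than the measure of $\S^n$, including zero, can be prescribed.
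\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the role of Lebesgue measure in the removability problem. A compact set $K\subset\S^n$ is called \textit{(quasi)conformally removable} if the only homeomorphisms of $\S^n$ that are (quasi)conformal off $K$ are the globally (quasi)conformal ones. Quasiconformal maps and their inverses preserve null sets \cite[Theorem 33.2]{Vai}. Thus one can prove that $K$ is non-removable by finding a homeomorphism, quasiconformal off $K$, that changes the measure of $K$ from zero to positive or from positive to zero.

Sets of $\sigma$-finite $(n-1)$-measure are removable \cite[Theorem 35.1]{Vai}. In the plane, sets of positive area are non-removable because the Beltrami equation can be solved. For $n\geq3$ the known non-removable sets have a special structure. They include products of an uncountable set with an $(n-1)$-cube (see \cite{KW}), the Cantor sets in $\R^3$ constructed by Bishop \cite{Bis98}, and \textit{Sierpi\'nski spaces}. The latter are the nowhere dense continua in $\S^n$ whose complementary components $U_1,U_2,\dots$ have disjoint closures, have diameters tending to $0$, and are complements of $n$-cells. Following the planar work \cite{Nta}, Ntalampekos and Wu proved the next theorem.

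\begin{theorem}[{\cite[Theorem 1.3]{NW}}]\label{thm:NW}
Every Sierpi\'nski space $X\subset\S^n$, $n\geq2$, is mapped onto a set of positive measure by a homeomorphism of $\S^n$ that is conformal off $X$.
\end{theorem}

Bishop \cite{Bis98} asked whether every set of positive volume in $\R^3$ is non-removable. A stronger problem, opposite in direction to Theorem \ref{thm:NW}, is posed in \cite[Question 1]{NW}; compare \cite[Question 3]{Bis94}.

\begin{question}
Can every compact set $K\subset \S^n$ of positive measure, or at least a subset of it of positive measure, be sent to a null set by a homeomorphism that is quasiconformal off $K$?
\end{question}

Kaufman and Wu \cite{KW} settled the version with a subset for $n=2$. To our knowledge, that version was open for all $n\geq3$, and the version with the entire set was open even in the plane. Our main result answers both.

\begin{theorem}\label{thm:main}
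Let $X\subset\S^n$, $n\geq2$, be a compact set with empty interior and let $\varepsilon>0$. Then there exists a homeomorphism $f\colon\S^n\to\S^n$, as close to the identity as we wish, that is $(1+\varepsilon)$-quasiconformal in $\S^n\setminus X$ and maps $X$ onto a set of measure zero. If $n=2$, then $X$ is also mapped onto a set of measure zero by a homeomorphism that is conformal off $X$.
\end{theorem}

The statement is optimal. The assumption on the interior is clearly necessary. Moreover, one cannot take $\varepsilon=0$ when $n\geq3$: as noted in \cite{NW}, if $\S^n\setminus X$ is connected and dense, then Liouville's theorem forces a homeomorphism that is conformal off $X$ to be a M\"obius map.

\begin{corollary}\label{cor:nonremovable}
Every compact subset of $\S^n$, $n\geq2$, of positive measure is quasiconformally non-removable. Hence, in all dimensions, quasiconformally removable sets are conformally removable.
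\end{corollary}

For Sierpi\'nski spaces we obtain the full range of measures in Theorem \ref{thm:NW}. The new case is $m=0$, $n\geq 3$; the positive values are deduced from Theorem \ref{thm:NW}, which we do not reprove.

\begin{corollary}\label{cor:sierpinski}
Let $X\subset\S^n$, $n\geq2$, be a Sierpi\'nski space, let $0\leq m<|\S^n|$, and let $\varepsilon>0$. Then there exists a homeomorphism of $\S^n$ that maps $X$ onto a Sierpi\'nski space of measure $m$ and is $(1+\varepsilon)$-quasiconformal off $X$. If $m>0$, it can be taken conformal off $X$.
\end{corollary}

Read backwards, Theorem \ref{thm:main} produces null sets that behave as in Theorem \ref{thm:NW}, up to the factor $1+\varepsilon$, in every topological type for which this is possible.

\begin{corollary}\label{cor:types}
Let $Y\subset\S^n$, $n\geq2$, be an uncountable compact set with empty interior and let $\varepsilon>0$. Then some homeomorphism of $\S^n$ takes $Y$ onto a null set $X$ that is mapped onto a set of positive measure by a homeomorphism that is $(1+\varepsilon)$-quasiconformal off $X$. In particular, $X$ is quasiconformally non-removable.
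\end{corollary}

Unlike the proof of Theorem \ref{thm:NW}, our argument is analytic. Near a density point of $X$ the complement of $X$ is an open set of small measure with no further structure. We enlarge it by alternating two operations. One multiplies the measure of a small set by a large factor with bounded distortion. The other makes a given map nearly conformal on a slightly smaller set, and takes the place of the Beltrami equation.

Both operations consist of many small perturbations, each of which increases a suitable function $\Theta$ of the derivative. Where the matrix $D\Theta$ is invertible we use a vector field with prescribed divergence on a set of small measure. It is found by duality, in the manner of Uy's theorem \cite{Uy}, \cite{Khr}, together with a compactness argument of De Philippis and Rindler \cite{DR}; see \cite{DM} for related results on singular measures. Where $D\Theta$ is singular we use the corrugations of Nash and Kuiper \cite{Nas}, \cite{Kui}; folded surfaces also underlie the example in \cite{Bis98}. Corrugations can lower the distortion because the linear dilatation is not rank-one convex for $n\geq3$, a discovery of Iwaniec \cite{Iwa}; see also \cite{HM}.

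In Section \ref{sec:main} we derive the results above from Lemma \ref{lem:key}. This lemma is proved in Section \ref{sec:key} by means of the two operations, which are constructed in Section \ref{sec:props}. Section \ref{sec:facts} collects the analytic facts used in the construction.

\section{Proof of main result}\label{sec:main}

We write $|\cdot|$ for measure and for the Euclidean norm of vectors, matrices, and tensors. The open unit ball of $\R^n$ is $\B$. For $A$ in the set $\GL$ of $n\times n$ matrices with positive determinant, let $\lambda_1\geq\dots\geq\lambda_n$ be the singular values and let $\kappa(A)=\lambda_1/\lambda_n$. Note that $\kappa(AA')\leq\kappa(A)\kappa(A')$. A \textit{bi-Lipschitz map} always means an orientation-preserving bi-Lipschitz homeomorphism of $\R^n$. Such a map $f$ is $H^{n-1}$-quasiconformal in any open set where $\kappa(Df)\leq H$ a.e.

The point of the following key lemma is that $c$ does not depend on $U$ or $H'$.

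\begin{lemma}\label{lem:key}
For each $H>1$ there exists $c=c(n,H)>0$ with the following property. Let $U\subset\B$ be an open set that meets $\frac12\B$ and let $H'>1$. Then there exist a compact set $F\subset U$ and a bi-Lipschitz map $h$, equal to the identity outside $\B$, such that
\[
|h(F)|\geq c,\qquad \kappa(Dh)\leq HH'\ \text{ a.e.\ in }F,\qquad \kappa(Dh)\leq H'\ \text{ a.e.\ in }U\setminus F.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $X\subset\R^n$. Fix $H>1$ and $H_k>1$ with $(H\prod_{k\geq1} H_k)^{n-1}\leq1+\varepsilon$. Let $c=c(n,H)$ and $c'=c/(4|\B|)$. Starting from $f_0=\mathrm{id}$ and $F_0=\emptyset$, we construct bi-Lipschitz maps $f_k$ and compact sets $F_k\subset\R^n\setminus X$ such that
\begin{enumerate}[(a)]
\item $\kappa(Df_k)\leq HH_1\cdots H_k$ a.e.\ in $F_k$, and $\kappa(Df_k)\leq H_1\cdots H_k$ a.e.\ outside $X\cup F_k$,
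\item $|f_k(X)|\leq(1-c')|f_{k-1}(X)|$, and
\item $|f_k-f_{k-1}|\leq\delta_k$, where $\delta_k>0$ may be prescribed once $f_{k-1}$ is known.
\end{enumerate}

Let $Y=f_{k-1}(X)$. If $|Y|=0$, we change nothing. Otherwise, by the Lebesgue density theorem and Vitali's covering theorem, there are finitely many disjoint balls $B_i$ of radii $r_i<\delta_k/2$, disjoint from $f_{k-1}(F_{k-1})$, with
\[
|B_i\setminus Y|\leq cr_i^n/2\quad\text{and}\quad\sum_i|B_i|\geq|Y|/2.
\]
Since $Y$ has empty interior, $B_i\setminus Y$ meets $\frac12B_i$. We apply Lemma \ref{lem:key}, rescaled to $B_i$, to this set with $H'=H_k$. Let $h$ be the composition of the resulting maps and $F$ the union of the resulting compact sets. Put $f_k=h\circ f_{k-1}$ and $F_k=F_{k-1}\cup f_{k-1}^{-1}(F)$. Then (a) and (c) hold. Property (b) follows by summing
\[
|h(Y\cap B_i)|\leq|B_i|-cr_i^n\leq|Y\cap B_i|-cr_i^n/2.
\]

If $\delta_k\to0$ fast enough, then $f_k$ and $f_k^{-1}$ converge uniformly, so $f=\lim f_k$ is a homeomorphism close to the identity. We can also ensure that, for each $k$, the set $f(X)$ lies in a neighborhood of $f_k(X)$ of measure less than $|f_k(X)|+2^{-k}$. Hence $|f(X)|=0$. By (a), each $f_k$ is $(1+\varepsilon)$-quasiconformal off $X$, and therefore so is $f$ \cite[Section 37]{Vai}.

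If $n=2$, let $w$ be a quasiconformal map of $\S^2$ that has the same Beltrami coefficient as $f^{-1}$ off $f(X)$. Then $w\circ f$ is conformal off $X$ and maps $X$ onto a null set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonremovable}]
A compact set $K$ of positive measure contains a compact set $X$ of positive measure with empty interior. The map that Theorem \ref{thm:main} provides for $X$ is quasiconformal off $K$, but not globally, since its inverse does not preserve null sets. Consequently, if $K$ is quasiconformally removable, then $|K|=0$. A homeomorphism that is conformal off $K$ is then $1$-quasiconformal, and thus conformal \cite{Geh}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sierpinski}]
For $m=0$ apply Theorem \ref{thm:main}. For $m>0$ let $Y$ be the image of $X$ in Theorem \ref{thm:NW}. The function $g\mapsto|g(Y)|$ is continuous on the connected group of orientation-preserving M\"obius maps. Dilations about a density point of $Y$ and about a point outside $Y$ give values arbitrarily close to $|\S^n|$ and to $0$, so $m$ is attained.
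\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:types}]
We may assume that $Y\subset(0,1)^n$. Let $\nu$ be the average of Lebesgue measure on $[0,1]^n$ and a non-atomic probability measure on $Y$. It has no atoms, is positive on non-empty open sets, and vanishes on the boundary. By the Oxtoby--Ulam theorem \cite{OU}, there is a homeomorphism $g$ of the cube, fixing its boundary pointwise, with $|g(E)|=\nu(E)$ for all Borel sets $E$. Extend $g$ by the identity. Then $|g(Y)|\geq1/2$. If $f$ is given by Theorem \ref{thm:main} for $g(Y)$, the set $X=f(g(Y))$ and the map $f^{-1}$ are as required.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

For a bounded open set $\Omega\subset\R^n$ let $d_\Omega(x)=\dist(x,\R^n\setminus\Omega)$.

\begin{definition}
The class $\Reg(\Omega,H,M)$ consists of the bi-Lipschitz maps $f$ that are $C^2$ in $\Omega$ and satisfy
\[
\kappa(Df)\leq H\quad\text{and}\quad|D^2f|\leq M|Df|/d_\Omega\quad\text{in }\Omega.
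\]
\end{definition}

Integrating the second inequality along a segment gives
\begin{equation}\label{eq:harnack}
e^{-M}|Df(x)|\leq|Df(y)|\leq e^M|Df(x)|\quad\text{if }x\in\Omega,\ |y-x|\leq d_\Omega(x)/2.
\end{equation}
The class grows when $\Omega$ shrinks. More generally, if $f\in\Reg(\Omega,H,M)$ is the identity outside a closed set $Z$, then
\begin{equation}\label{eq:local}
d_{\Omega'}\leq d_\Omega\text{ on }Z\quad\text{implies}\quad f\in\Reg(\Omega',H,M).
\end{equation}

From now on $E$ denotes a bounded open set. For $0<t<1$ let $E[t]$ be the union of all open balls $B$ with $|E\cap B|>t|B|$. This is a bounded open set that contains $E$ and shrinks as $t$ increases. The $5r$-covering lemma gives
\begin{equation}\label{eq:weak}
|E[t]|\leq5^n|E|/t.
\end{equation}

We now state the two operations. They are proved in the next section.

\begin{prop}[Correction]\label{prop:correct}
Given $H,M\geq1$ and $H'>1$, there exist $\theta\in(0,1)$ and $L\geq1$ with the following property. If $0<t<\theta$ and $f\in\Reg(E[t],H,M)$, then there exists $f'\in\Reg(E[t/\theta],H',1)$ such that
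\begin{enumerate}[\upshape(i)]
\item $f'\circ f^{-1}$ is $L$-bi-Lipschitz,
\item $\kappa(Df')\leq HH'$ a.e.\ in $E[t]$, and
\item $f'=f$ outside $E[t]$ and on every open set on which $f$ is the identity.
\end{enumerate}
\end{prop}

\begin{prop}[Expansion]\label{prop:expand}
There exists $H_0=H_0(n)$ such that for each $G>1$ there are $\delta>0$ and $L\geq1$ with the following property. Let $T\subset W$ be non-empty bounded open sets, $r>0$, and $|W|\leq\delta r^n$. Then there exists an $L$-bi-Lipschitz map $g\in\Reg(W,H_0,1)$, equal to the identity outside the $r$-neighborhood of $T$, with $|g(T)|\geq G|T|$.
\end{prop}

Since $H_0$ is independent of $G$, the gain from an expansion can exceed the loss from the correction that follows it. We need two estimates in order to combine them.

\begin{lemma}\label{lem:two}
\begin{enumerate}[\upshape(a)]
\item If $f\in\Reg(\Omega,H,1)$ and $g\in\Reg(f(\Omega),H_0,1)$, then $g\circ f\in\Reg(\Omega,HH_0,M_0)$ with $M_0=M_0(n,H)\geq 1$.
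\item If $f\in\Reg(E[t],H,1)$ and $10^nt<1$, then $|f(E[10^nt])|\leq C(n,H)|f(E)|/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x\in\Omega$ and let $\lambda_n$ be the least singular value of $Df(x)$. For a small $a=a(n,H)$ we have $|Df-Df(x)|\leq\lambda_n/2$ on the closed ball of radius $ad_\Omega(x)$ about $x$, and so $|f(y)-f(x)|\geq\lambda_n|y-x|/2$ there. As $f$ is a homeomorphism, $d_{f(\Omega)}(f(x))\geq a\lambda_nd_\Omega(x)/2$. The claim follows from the chain rule.

(b) If $|E\cap B|>10^nt|B|$, then $10B\subset E[t]$. By \eqref{eq:harnack} the Jacobian of $f$ is comparable to a constant on $5B$, so $|f(5B)|\leq C|f(E\cap B)|/t$. Now apply the $5r$-covering lemma.
\end{proof}

\begin{lemma}\label{lem:passes}
For each $H>1$ there exists $c_0=c_0(n,H)>0$ with the following property. If $V\subset\B$ is open and $|V\cap\frac12\B|\geq m>0$, then there exists $f\in\Reg(V,H,1)$, equal to the identity outside $\frac34\B$, with $|f(V)|\geq c_0$. The map $f$ is $L$-bi-Lipschitz with $L=L(n,H,m)$.
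\end{lemma}

\begin{proof}
Let $\theta_1,L_1$ be given by Proposition \ref{prop:correct} with $HH_0,M_0,H$ in place of $H,M,H'$. Set
\[
\theta=10^{-n}\theta_1,\qquad\alpha=4^{-n}\theta,\qquad G=L_1^n/\alpha,
\]
and let $\delta,L_2$ be given by Proposition \ref{prop:expand} for this $G$. We take $c_0=\alpha^{j_0}$, where $j_0\geq2$ is large. The integer $j_0$ and the constants $C$ below depend only on $n$ and $H$. Define
\[
B_j=(\tfrac12+2^{-j})\B\quad\text{and}\quad\Omega_j=(V\cap B_{j-1})[\theta^j].
\]
Let $k\geq1$ be the least integer with $|V\cap B_k|\geq\alpha^k$. It is bounded in terms of $\alpha$ and $m$. If $k\leq j_0$, take $f=\mathrm{id}$. Otherwise, for $j=k,k-1,\dots,j_0$ we construct $(L_1L_2)^{k-j}$-bi-Lipschitz maps $f_j$ with
\[
f_j\in\Reg(\Omega_j,H,1),\qquad f_j=\mathrm{id}\text{ outside }B_j,\qquad|f_j(V\cap B_j)|\geq\alpha^j.
\]

Put $f_k=\mathrm{id}$. Suppose that $j_0\leq j<k$ and that $f=f_{j+1}$ has been constructed. Let $E=V\cap B_{j-1}$, $t=\theta^{j+1}$, and $r=2^{-j-2}$, and let $N$ be the $r$-neighborhood of $B_{j+1}$. By the minimality of $k$ we have $|E|<\alpha^{j-1}$, so $|E[t]|\leq C4^{-nj}$ by \eqref{eq:weak}. If $j_0$ is large, it follows that
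\begin{equation}\label{eq:smallballs}
\text{every ball contained in $E[t]$ has diameter less than $r$.}
\end{equation}
Such a ball lies in $B_j$ if it meets $N$. Hence $E[t]\cap N=\Omega_{j+1}\cap N$, and $d_{E[t]}\leq d_{\Omega_{j+1}}$ on $\overline{B_{j+1}}$. By \eqref{eq:local}, $f\in\Reg(E[t],H,1)$.

Let $T=f(V\cap B_{j+1})$, so $T\subset B_{j+1}$ and $|T|\geq\alpha^{j+1}$. If $|T|\geq\alpha^j$, we may take $f_j=f$, because $\Omega_j\subset E[t]$. If not, then $|f(E)|\leq|T|+|E|\leq2\alpha^{j-1}$. By Lemma \ref{lem:two}(b), the set $W=f(E[10^nt])\supset T$ satisfies
\[
|W|\leq C4^{-nj}\leq\delta r^n,
\]
provided that $j_0$ is large. Let $g$ be given by Proposition \ref{prop:expand}. Then $g\circ f$ is the identity outside $N$, and it belongs to $\Reg(E[10^nt],HH_0,M_0)$ by Lemma \ref{lem:two}(a). Since $10^nt/\theta_1=\theta^j$, Proposition \ref{prop:correct} turns it into a map $f_j\in\Reg(\Omega_j,H,1)$ that is the identity outside $\overline N\subset B_j$. Moreover,
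\[
|f_j(V\cap B_j)|\geq L_1^{-n}G|T|\geq\alpha^j.
\]
This completes the induction.

Finally, $\Omega_{j_0}$ contains $V\cap B_{j_0-1}$, and by \eqref{eq:smallballs} it contains no ball of radius $2^{-j_0}$. Thus $d_V\leq d_{\Omega_{j_0}}$ on $\overline{B_{j_0}}$, and $f_{j_0}\in\Reg(V,H,1)$ by \eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Let $c_0,L$ be given by Lemma \ref{lem:passes} with $m=|U\cap\frac12\B|$. Let $\theta$ be given by Proposition \ref{prop:correct} for $H$, $H'$, and $M=1$, and put $t=\theta/2$. By \eqref{eq:weak} there is a compact set $F\subset U$ such that $E=U\setminus F$ satisfies
\[
|E[t]|<\min\{|\tfrac14\B|,\ c_0/(2L^n)\}.
\]
Apply Lemma \ref{lem:passes} to $V=U\cup(E[t]\cap\B)$ to obtain an $L$-bi-Lipschitz map $f$. We have $d_{E[t]}\leq d_V$ on the closure of $\frac34\B$, so $f\in\Reg(E[t],H,1)$. Let $h$ be the map obtained from $f$ by Proposition \ref{prop:correct}.

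Then $h$ is the identity outside $\B$, and $\kappa(Dh)\leq H'$ in $E[1/2]\supset U\setminus F$. Also, $\kappa(Dh)\leq HH'$ a.e.\ in $E[t]$, while $Dh=Df$ a.e.\ in $F\setminus E[t]$. Since $V\setminus E[t]\subset F$,
\[
|h(F)|\geq|f(V\setminus E[t])|\geq c_0-L^n|E[t]|\geq c_0/2.
\]
The lemma follows with $c=c_0/2$.
\end{proof}

\section{Proof of Propositions \ref{prop:correct} and \ref{prop:expand}}\label{sec:props}

A \textit{cone} is a subset of $\GL$ that is invariant under multiplication by positive numbers. We call it \textit{compact} if its intersection with $\{|A|=1\}$ is compact; an example is $\{\kappa\leq H\}$. Let $\Theta\in C^3(\GL)$ be positively homogeneous of degree $m$. We regard $D\Theta(A)$ as a matrix via the inner product $A\cdot A'=\tr(A^TA')$, and we write $b\otimes\eta$ for the matrix $(b_i\eta_j)$. Consider the following conditions at a point $A$.
\begin{enumerate}
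\item[(I)] $D\Theta(A)$ is invertible.
\item[(II)] $D^2\Theta(A)[b\otimes\eta,b\otimes\eta]>0$ for some $b,\eta\in\R^n$.
\item[(II$^*$)] Condition (II) holds with $D\Theta(A)\eta$ non-zero and orthogonal to $b$.
\end{enumerate}

\begin{lemma}\label{lem:step}
Let $\Theta$ be smooth in an open cone $\mathcal O$, and let $\Sigma\subset\mathcal O$ be a compact cone at each point of which \textup{(I)} or \textup{(II)} holds. Given $H\geq1$, there exist $C,s_0>0$ such that for all $0<s<s_0$ and $M\geq1$ there are $\theta\in(0,1)$ and $M'\geq M$ with the following property.

Let $0<t<\theta$, $\Omega=E[t]$, $\Omega'=E[t/\theta]$, and $f\in\Reg(\Omega,H,M)$. Let $\chi\colon\R^n\to[0,1]$ be smooth, with $|D^k\chi|\leq d_\Omega^{-k}$ in $\Omega$ for $k=1,2$, and let $T\subset\Omega'\cap\{\chi=1\}$ be measurable. Then there exists $f'\in\Reg(\Omega',2H,M')$ such that
\begin{enumerate}[\upshape(a)]
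\item $f'\circ f^{-1}$ is $C$-bi-Lipschitz and $|Df'-Df|\leq Cs|Df|$ a.e.,
\item $f'=f$ outside $\Omega$, on $\{\chi=0\}$, and near each $x\in\Omega$ with $Df(x)\notin\mathcal O$, and
\item the following inequality holds after integration over $T$:
\[
\Theta(Df')\geq\Theta(Df)+\bigl(s^2\mathbf 1_\Sigma(Df)-Cs^3\bigr)|Df|^m.
\]
\end{enumerate}
If \textup{(I)} or \textup{(II$^*$)} holds at each point of $\Sigma$, then \textup{(c)} can be achieved pointwise in $T$.
\end{lemma}

\begin{proof}
The constants in $O(\cdot)$ depend only on $\Theta,\mathcal O,\Sigma,H$, and not on $s$ or $M$.

\smallskip
\textit{Step 1: coefficients.} Write $\sigma=D\Theta$. For $A_0\in\Sigma$ let $\varrho\geq0$ be smooth, homogeneous of degree $0$, positive at $A_0$, and supported in a sufficiently small compact cone in $\mathcal O$ around $A_0$. If (I) holds at $A_0$, put $\gamma(A)=\varrho(A)|A|^m$ and $P=\gamma\,(\sigma^T)^{-1}$. Then for all matrices $Y$,
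\begin{equation}\label{eq:first}
\sigma(A)\cdot(P(A)Y)=\gamma(A)\tr Y.
\end{equation}
If (II) holds at $A_0$ with vectors $b_0,\eta$, put
\[
b(A)=\varrho(A)|A|b_0,\qquad\gamma(A)=\tfrac14D^2\Theta(A)[b(A)\otimes\eta,b(A)\otimes\eta],\qquad a(A)=0.
\]
In case (II$^*$), replace $b_0$ here by its orthogonal projection onto $(\sigma(A)\eta)^\perp$, and take instead $a=-\gamma\,\sigma\eta/|\sigma\eta|^2$. Set
\[
Z(A,\tau,\vartheta)=\bigl(\tau b(A)\cos\vartheta+\tau^2a(A)\cos2\vartheta\bigr)\otimes\eta.
\]
For $\kappa(A)\leq2H$ and small $\tau\geq0$, Taylor's formula gives
\begin{equation}\label{eq:second}
\Theta(A+Z(A,\tau,\vartheta))=\Theta(A)+\tau^2\gamma(A)+O(\tau^3|A|^m).
\end{equation}
In case (II) this holds after averaging over $\vartheta\in[0,2\pi]$. In case (II$^*$) it holds for every $\vartheta$, because the linear term in $\tau$ vanishes and $2\cos^2\vartheta-\cos2\vartheta=1$.

In all cases $P,a,b$ are smooth and homogeneous of degree $1$, while $\gamma\geq0$ is smooth, homogeneous of degree $m$, and positive at $A_0$. We select finitely many points $A_0$ and multiply the functions $\varrho$ by a large constant, so that the sum of the functions $\gamma$ is at least $|A|^m$ on $\Sigma$. By adding the pairs $(P,\gamma)$ of type (I), we may assume that there is just one such pair, possibly zero.

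\smallskip
\textit{Step 2: the form of the perturbations.} We modify $f$ twice for each pair $(a,b)$ and then once using $P$. In Steps 2--4, $f$ denotes the current map and $M$ its current constant. Each modification replaces $f$ by $f+u$, where $u=0$ outside $\Omega$, while in $\Omega$ the map $u$ is locally Lipschitz, $|u|/d_\Omega$ is bounded, and $Du=O(s|Df|)$ a.e. The number of modifications is fixed, so for small $s_0$ all the maps satisfy $\kappa(Df)\leq2H$ a.e.\ in $\Omega$. Moreover, $w=u\circ f^{-1}$ is Lipschitz in $\R^n$ with $|Dw|\leq1/2$ a.e. Thus $f+u=(\mathrm{id}+w)\circ f$, and $\mathrm{id}+w$ is $2$-bi-Lipschitz. This will give (a).

Let $\rho$ be the regularized distance of $\Omega$ and let $\tilde A=(Df)_\omega$; see \eqref{eq:smoothing}. By \eqref{eq:harnack} and \eqref{eq:smoothbound}, if $\omega$ is small in terms of $s$ and $M$, then
\[
|\tilde A-Df|\leq s^3|Df|\quad\text{and}\quad|D^k\tilde A|\leq C(s,M)|Df|d_\Omega^{-k},\quad k=1,2.
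\]
The coefficients will be evaluated at $\tilde A$. Their supports are compact cones in $\mathcal O$. Hence, for small $s_0$, the functions $a(\tilde A)$, $b(\tilde A)$, $P(\tilde A)$ vanish near each point where $Df\notin\mathcal O$. Property (b) will therefore be evident from the formulas.

\smallskip
\textit{Step 3: corrugations.} Fix $\zeta\in C_c^\infty((1/2,2))$ with $\zeta\geq0$ and $\sum_{j\in\mathbb Z}\zeta(2^jr)^2=1$ for all $r>0$. Given $a,b,\eta$, a frequency $\Lambda$, and a phase $\vartheta$, let $\tau_j=s\chi\,\zeta(2^j\rho)$, $\vartheta_j(x)=\vartheta+2^j\Lambda\,\eta\cdot x$, and
\[
u=\sum_{j\text{ even}}\frac1{2^j\Lambda}\Bigl(\tau_jb(\tilde A)\sin\vartheta_j+\tfrac12\tau_j^2a(\tilde A)\sin2\vartheta_j\Bigr).
\]
The terms have disjoint supports, and $d_\Omega$ is comparable to $2^{-j}$ on the support of $\tau_j$. The derivatives that fall on $\tau_j$ or $\tilde A$ contribute at most $C(s,M)|Df|/\Lambda$ to $Du$. Taking $\Lambda$ large in terms of $s$ and $M$, we get
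\[
Du=\sum_{j\text{ even}}Z(Df,\tau_j,\vartheta_j)+O(s^3|Df|)\quad\text{and}\quad|D^2u|\leq C(s,M)|Df|/d_\Omega.
\]
Thus $f+u\in\Reg(\Omega,2H,M_1)$, where $M_1$ is controlled by $s$ and $M$. By \eqref{eq:second},
\[
\Theta(Df+Du)\geq\Theta(Df)+\gamma(Df)\sum_{j\text{ even}}\tau_j^2-O(s^3|Df|^m).
\]
This holds pointwise in case (II$^*$). In case (II), by Fubini's theorem, it holds after integration over $T$ for some phase $\vartheta$. We repeat the construction for the new map with odd $j$, and then treat the other pairs $(a,b)$ in turn. Note that $\sum_{j\in\mathbb Z}\tau_j^2=s^2$ on $T$.

\smallskip
\textit{Step 4: the last modification.} Let $v$ be the vector field of Lemma \ref{lem:field} for a small $\beta>0$, and put $u=s^2\chi P(\tilde A)v$. The derivatives that fall on $\chi$ or $\tilde A$ contribute at most $C(s,M)\beta|Df|$ to $Du$. We fix $\beta$, and with it $\theta$, so that
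\[
Du=s^2\chi P(Df)Dv+O(s^3|Df|)\quad\text{a.e.\ in }\Omega.
\]
Since $d_{\Omega'}\leq d_\Omega$, we have $|D^2u|\leq C(s,M)|Df|/d_{\Omega'}$ in $\Omega'$. Hence $f'=f+u\in\Reg(\Omega',2H,M')$ for a suitable $M'$. By \eqref{eq:first}, and since $|Dv|\leq C(n)$ and $\Div v\geq1$ in $\Omega'$,
\[
\Theta(Df+Du)\geq\Theta(Df)+s^2\gamma(Df)-O(s^3|Df|^m)\quad\text{in }T.
\]

Each intermediate derivative differs from the original one by $O(s|Df|)$. Therefore, in all of these inequalities we may evaluate $\gamma$ at the original derivative, at the cost of $O(s^3|Df|^m)$. Adding them gives (c).
\end{proof}

We apply the lemma to two symmetric functions of the variables $y_i=\log\lambda_i$. Such functions are invariant under left and right multiplication by rotations, so it suffices to verify the conditions at $A=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$. There the gradient is a diagonal matrix, by invariance under conjugation with diagonal matrices of signs. Subscripts on $\Phi$ and $\psi$ below denote derivatives in the variables $y_i$.

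For an even integer $p\geq 2$ define
\[
\Phi(A)=\frac1p\log\sum_i\lambda_i^p+\frac1p\log\sum_i\lambda_i^{-p}.
\]
This function is smooth on $\GL$ and homogeneous of degree $0$, and
\begin{equation}\label{eq:Phi}
\log\kappa\leq\Phi\leq\log\kappa+(2/p)\log n.
\end{equation}

\begin{lemma}\label{lem:algebra}
Let $1<H_1<H_2$. If $p$ is large enough, then $\Theta=-\Phi$ satisfies \textup{(I)} or \textup{(II$^*$)} at every $A$ with $H_1\leq\kappa(A)\leq H_2$.
\end{lemma}

\begin{proof}
Let $A$ be diagonal with $\lambda_n=1$. Constants will depend only on $n,H_1,H_2$. With $\pi_i^\pm=\lambda_i^{\pm p}/\sum_j\lambda_j^{\pm p}$ we have
\[
\Phi_i=\pi_i^+-\pi_i^-,\qquad\sum_{i,j}\Phi_{ij}z_iz_j\leq p\sum_i(\pi_i^++\pi_i^-)z_i^2,\qquad\pi_i^+\pi_i^-\leq H_1^{-p}.
\]
As $\pi_1^+,\pi_n^-\geq1/n$, both $\Phi_1$ and $-\Phi_n$ lie in $[1/(2n),1]$ for large $p$.

Suppose that $D\Phi(A)=\operatorname{diag}(\Phi_i/\lambda_i)$ is singular, say $\Phi_k=0$. Then $\lambda_1>\lambda_k>\lambda_n$ and $\pi_k^+=\pi_k^-\leq H_1^{-p/2}$. Put $q=p^{-2}$, $x_i=(q\lambda_i/|\Phi_i|)^{1/2}$ for $i\in\{1,n\}$, and
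\[
\eta=x_1e_1+e_k+x_ne_n,\qquad b=x_1e_1-e_k+x_ne_n,\qquad Y=b\otimes\eta.
\]
Then $D\Phi(A)\eta\neq0$ and $b\cdot D\Phi(A)\eta=q-q=0$.

Along the line $A+\tau Y$ only the block with indices $1,k,n$ changes, and its singular values at $\tau=0$ are distinct. Second-order perturbation theory, applied to the symmetric matrix with this block and its transpose off the diagonal, gives
\[
\lambda_i'(0)=Y_{ii},\qquad\frac{\lambda_i''(0)}2=\sum_{j\in\{1,k,n\}\setminus\{i\}}\left(\frac{(Y_{ij}+Y_{ji})^2}{4(\lambda_i-\lambda_j)}+\frac{(Y_{ij}-Y_{ji})^2}{4(\lambda_i+\lambda_j)}\right).
\]
For $i\in\{1,n\}$ we have $Y_{ik}=-Y_{ki}=x_i$, while $Y_{1n}=Y_{n1}=O(q)$ and $Y_{ii}=O(q)$. Hence, for these $i$,
\[
y_i'(0)=O(q)\quad\text{and}\quad\frac{y_i''(0)}2=\frac{x_i^2}{\lambda_i(\lambda_i+\lambda_k)}+O(q^2).
\]
Also $|y_k'(0)|\leq1$, and $y_k''(0)$ plays no role because $\Phi_k=0$. By the chain rule,
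\[
\tfrac12D^2\Phi(A)[Y,Y]\leq\frac q{\lambda_1+\lambda_k}-\frac q{\lambda_n+\lambda_k}+Cp\bigl(q^2+H_1^{-p/2}\bigr).
\]
The first two terms add up to at most $-p^{-2}(H_1-1)/(4H_2^2)$, and the last one is $O(p^{-3})$. Thus (II$^*$) holds for $-\Phi$ when $p$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:correct}]
Put $\ell_0=\frac14\log H'$, $\ell_1=\log H+3\ell_0$, and
\[
\Sigma=\{\ell_0\leq\log\kappa\leq\ell_1\},\qquad\mathcal O=\{\kappa>1\}.
\]
Choose $p$ so that Lemma \ref{lem:algebra} applies on $\Sigma$ and $(2/p)\log n\leq\ell_0$. By \eqref{eq:Phi}, $\Sigma$ contains $\{2\ell_0\leq\Phi\leq\ell_1\}$. We use the pointwise form of Lemma \ref{lem:step} with $\Theta=-\Phi$, $\chi=1$, $T=\Omega'$, and $e^{\ell_1}$ in place of $H$. For a fixed small $s$, independent of $M$, it yields the following. If $\Phi(Df)\leq\ell$ in $\Omega$, where $3\ell_0\leq\ell\leq\ell_1$, then
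\[
\Phi(Df')\leq\ell-s^2/2\ \text{ in }\Omega'\quad\text{and}\quad\Phi(Df')\leq\ell_1+\ell_0=\log(HH')\ \text{ a.e.\ in }\Omega.
\]
Indeed, by (c), at points of $\Omega'$ where $\Phi(Df)\geq2\ell_0$ the value drops by at least $s^2-Cs^3$, and at the other points it stays below $2\ell_0+Cs^3$. The second bound follows from (a).

We start with $\ell=\ell_1$ and iterate, each time taking the previous $\Omega'$ as the new $\Omega$, until $\ell<3\ell_0$. The number of steps and the constants of each step depend only on $n,H,H',M$. We arrive at a map $f'\in\Reg(E[t/\theta_*],H',M_*)$, where $\theta_*$ and $M_*$ depend only on these parameters. By Lemma \ref{lem:levels}, $M_*d_{E[t/\theta]}\leq d_{E[t/\theta_*]}$ if $\theta/\theta_*$ is small, and then $f'\in\Reg(E[t/\theta],H',1)$. The assumption $t<\theta$ ensures that all the levels used are less than $1$.

Properties (i) and (iii) follow from (a) and (b). So does (ii), since each step gives this bound a.e.\ in its own set $\Omega$ and leaves the map unchanged elsewhere.
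\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:expand}]
Let $R=16n^2$ and $\bar y=\frac1n\sum_iy_i$, and define
\[
\psi(A)=1-R^{-2}\sum_i(y_i-\bar y)^2,\qquad\Theta(A)=\psi_+(A)^4\det A,\qquad\mathcal O=\{\psi>0\},
\]
where $\psi_+=\max\{\psi,0\}$. The function $\psi$ is a polynomial in $\log(A^TA)$, so it is smooth. Thus $\Theta$ is $C^3$, homogeneous of degree $n$, and smooth in $\mathcal O$. We have $\kappa<e^{2R}$ in $\mathcal O$, and we set $H_0=2e^{2R}$.

We claim that (I) or (II) holds at each diagonal $A\in\mathcal O$. We have $\psi_i=-2R^{-2}(y_i-\bar y)$, $\psi_{ii}\geq-2R^{-2}$, and
\[
\lambda_i\frac{\partial\Theta}{\partial\lambda_i}=\psi^3(\psi+4\psi_i)\det A,\qquad\lambda_i^2\frac{\partial^2\Theta}{\partial\lambda_i^2}\geq4\psi^3(\psi_i+\psi_{ii})\det A.
\]
If (I) fails, then $\psi=-4\psi_k\leq8/R\leq1/2$ for some $k$, so $\sum_i(y_i-\bar y)^2\geq R^2/2$. Since $|y_i-\bar y|\leq n(\bar y-y_n)$ for all $i$, it follows that $\bar y-y_n>1$. Hence $\psi_n+\psi_{nn}>0$, and (II) holds with $b=\eta=e_n$.

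Let $\Sigma=\{\psi_+^4\geq1/(2G)\}$. Choose $\chi$ equal to $1$ on $T$ and vanishing outside its $r$-neighborhood, with $|D^k\chi|\leq(C_1(n)/r)^k$ for $k=1,2$. Starting with $g_0=\mathrm{id}$ and $M_0=1$, we apply Lemma \ref{lem:step} repeatedly with $H=H_0$ and a fixed small $s$. We obtain maps $g_i\in\Reg(W[t_i],H_0,M_i)$, where $M_i$ and $t_i/t_0$ depend only on $n,G,s,i$; the level $t_0$ is chosen below. The bound $H_0$ persists because $Dg_i$ changes only where it lies in $\mathcal O$, and there only by $O(s|Dg_i|)$.

Put $I_i=\int_T\Theta(Dg_i)$, so that $I_0=|T|$ and $I_i\leq|g_i(T)|$. Note that
\[
\mathbf 1_\Sigma(A)|A|^n\geq\Theta(A)-(\det A)/(2G).
\]
If $I_i\geq|T|$ and $|g_i(T)|<G|T|$, then (c) gives
\[
I_{i+1}\geq I_i+s^2(I_i-|T|/2)-C(n,G)s^3|T|\geq I_i+s^2|T|/4,
\]
provided that $s=s(n,G)$ is small. Consequently $|g_i(T)|\geq G|T|$ for some $i\leq N=\lceil4G/s^2\rceil$. We take $g=g_i$. By (a), its bi-Lipschitz constant is bounded in terms of $n$ and $G$, and by (b) it is the identity where $\chi=0$.

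It remains to fix $t_0$ and $\delta$. Using Lemma \ref{lem:levels}, choose $t_0=t_0(n,G)$ so small that $t_N<1/2$ and $M_Nd_{W[1/2]}\leq d_{W[t_N]}$. Then $g\in\Reg(W,H_0,1)$. Finally, by \eqref{eq:weak}, a small $\delta=\delta(n,G)$ gives $d_{W[t_0]}\leq r/C_1(n)$, so that $\chi$ is admissible at every step.
\end{proof}

\section{Analytic Facts}\label{sec:facts}

This section is independent of the preceding ones, apart from the notation and \eqref{eq:weak}.

\begin{lemma}\label{lem:levels}
Let $0<t<t'<1$, $x\in E[t]$, and $d=d_{E[t]}(x)$. Then, with $C=C(n)$,
\[
|E[t']\cap B(x,d/2)|\leq C(t/t')d^n\quad\text{and}\quad d_{E[t']}(x)\leq C(t/t')^{1/n}d.
\]
\end{lemma}

\begin{proof}
We may assume that $t'\geq3^nt$. Pick $z\notin E[t]$ with $|z-x|=d$. The density of $E$ is at most $t$ in every ball that contains $z$. Suppose that a ball $B$ meets $B(x,d/2)$ and that $|E\cap B|>t'|B|$. Then $z\notin3B$, so $B$ has radius less than $d$ and lies in $B(x,3d)$. The first inequality follows from \eqref{eq:weak} applied to $E\cap B(x,3d)$, whose measure is at most $t|B(x,3d)|$. The second follows from the first, because $B(x,d_{E[t']}(x)/2)\subset E[t']\cap B(x,d/2)$.
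\end{proof}

Every bounded open set $\Omega$ has a \textit{regularized distance} $\rho$ \cite[Chapter VI]{Ste}. This function satisfies $d_\Omega/C(n)\leq\rho\leq d_\Omega/2$ in $\R^n$, and it is smooth in $\Omega$ with $|D^k\rho|\leq C(n,k)d_\Omega^{1-k}$. Fix $\varphi\in C_c^\infty(\B)$ with $\varphi\geq0$ and $\int\varphi=1$. For a continuous function $w$ and $0<\omega<1$ put
\begin{equation}\label{eq:smoothing}
w_\omega(x)=\int w(x-\omega\rho(x)y)\varphi(y)\,dy.
\end{equation}
Changing variables and differentiating the kernel, we see that $w_\omega$ is smooth in $\Omega$ and
\begin{equation}\label{eq:smoothbound}
|D^kw_\omega(x)|\leq C(n,\omega)\,d_\Omega(x)^{-k}\osc_{B(x,d_\Omega(x)/2)}w,\qquad k=1,2.
\end{equation}

The next lemma uses the methods of \cite{Uy}, \cite{Khr}, and \cite{DR}.

\begin{lemma}\label{lem:div}
For each $\beta>0$ there exists $j=j(n,\beta)$ such that for every measurable set $V\subset\B$ with $|V|\leq1/j$ there is a Lipschitz map $v\colon\R^n\to\R^n$ with
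\[
|v|\leq\beta,\qquad|Dv|\leq j\ \text{ a.e.},\qquad\Div v=1\ \text{ a.e.\ in }V.
\]
\end{lemma}

\begin{proof}
Suppose that for each $j\in\mathbb N$ the conclusion fails for some $V_j$. The restrictions to $V_j$ of the functions $\Div v$, where $|v|\leq\beta$ and $|Dv|\leq j$, form a symmetric convex subset of $L^\infty(V_j)$. It is weak$^*$ compact by the Arzel\`a--Ascoli theorem, and it does not contain $1$. Hence there is $\mu_j\in L^1(\R^n)$, vanishing outside $V_j$, with $\int\mu_j=1$ and
\[
\Bigl|\int\mu_j\Div v\Bigr|\leq\max\{\|v\|_\infty/\beta,\ \|Dv\|_\infty/j\}\quad\text{for }v\in C_c^\infty(\R^n;\R^n).
\]
By the Hahn--Banach and Riesz theorems, $\nabla\mu_j=\Div S_j+Q_j$, where $S_j$ and $Q_j$ are matrix- and vector-valued measures with total variations $\|S_j\|\leq1/j$ and $\|Q_j\|\leq1/\beta$.

Let $\Gamma$ be the fundamental solution of the Laplacian and let $w_j=\sum_i\partial_i\Gamma*(Q_j)_i$. Since $|\nabla\Gamma(x)|\leq C|x|^{1-n}$, these functions are bounded in $L^q(2\B)$ for $1<q<n/(n-1)$. The function $z_j=\mu_j-w_j$ has Fourier transform
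\[
\widehat z_j(\xi)=|\xi|^{-2}\,\xi\cdot\widehat S_j(\xi)\xi.
\]
This tends to $0$ uniformly, so $z_j\to0$ in the sense of distributions. Second-order Riesz transforms are of weak type $(1,1)$ \cite[Chapters II, III]{Ste}. Applying this to mollifications of $S_j$ and passing to the limit gives $|\{|z_j|>\lambda\}|\leq C/(j\lambda)$ for all $\lambda>0$.

Thus $z_j\to0$ in measure. Also $\mu_j\to0$ in measure, because $|V_j|\to0$. It follows that $w_j\to0$ in measure, and therefore in $L^1(2\B)$ by the $L^q$ bound. Hence $\mu_j=z_j+w_j\to0$ in the sense of distributions in $2\B$. Testing with a function equal to $1$ on $\B$ contradicts $\int\mu_j=1$.
\end{proof}

\begin{lemma}\label{lem:field}
There exists $C=C(n)$ such that for each $\beta>0$ there is $\theta\in(0,1)$ with the following property. If $0<t<\theta$, $\Omega=E[t]$, and $\Omega'=E[t/\theta]$, then there exists a Lipschitz map $v\colon\R^n\to\R^n$, smooth in $\Omega'$, such that
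\[
|v|\leq\beta d_\Omega,\quad|Dv|\leq C\ \text{ a.e.\ in }\R^n,\qquad\Div v\geq1,\quad|D^2v|\leq C/d_{\Omega'}\ \text{ in }\Omega'.
\]
\end{lemma}

\begin{proof}
Let $0<r<1/10$. Take a maximal family of balls $B_i=B(x_i,r_i)$, with $x_i\in\Omega$ and $r_i=rd_\Omega(x_i)$, for which the balls $\frac1{10}B_i$ are disjoint. Then the balls $\frac12B_i$ cover $\Omega$, and the overlap of the $B_i$ is bounded in terms of $n$. So there is a smooth partition of unity $\{\chi_i\}$ in $\Omega$, subordinate to $\{B_i\}$, with $\sum_ir_i|D\chi_i|\leq C_2$, where $C_2=C_2(n)$ is independent of $r$.

By Lemma \ref{lem:levels}, $|\Omega'\cap B_i|\leq C\theta r^{-n}r_i^n$. If $\theta$ is small in terms of $n$ and $r$, then Lemma \ref{lem:div}, rescaled to $B_i$, gives vector fields $v_i$ with
\[
|v_i|\leq r_i/(4C_2),\qquad|Dv_i|\leq C(n),\qquad\Div v_i=1\ \text{ a.e.\ in }\Omega'\cap B_i.
\]
The field $w=\sum_i\chi_iv_i$, extended by zero, is $C(n)$-Lipschitz. It satisfies $|w|\leq C(n)rd_\Omega$, and $\Div w\geq3/4$ a.e.\ in $\Omega'$.

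Let $v=2w_\omega$, where \eqref{eq:smoothing} is formed with the regularized distance $\rho$ of $\Omega'$. Since $\rho$ is $C(n)$-Lipschitz and $\rho\leq d_\Omega/2$, the field $v$ is $C(n)$-Lipschitz and $|v|\leq C(n)rd_\Omega$. For $x\in\Omega'$,
\[
\Div v(x)\geq2\int(\Div w)(x-\omega\rho(x)y)\varphi(y)\,dy-C(n)\omega\geq1
\]
if $\omega=\omega(n)$ is small. The bound for $D^2v$ follows from \eqref{eq:smoothbound}. It remains to choose $r$ with $C(n)r\leq\beta$.
\end{proof}

\end{document}
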